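\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\wn}[2]{|\,#1\,|_{w,#2}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tw}{\widetilde{w}}
\newcommand{\tv}{\widetilde{v}}
\newcommand{\BS}{K_{BS}\star}

\title{Sharp asymptotics around Oseen vortices for a density-dependent incompressible viscous fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
L.M.~Rodrigues proved that Oseen vortices are stable in a Gaussian weighted space under small regular perturbations of density and vorticity, with any rate $t^{-\gamma}$, $\gamma<\frac12$. We obtain the optimal rate $t^{-1/2}$ in the same space for perturbations of any size, the density being merely bounded and possibly vanishing. We show that the flow map converges up to an explicit rigid motion. For non-zero circulation, we also identify the terms through which the inhomogeneity first shows in the vorticity. In the weighted norm their exact size is $t^{-3/2}\sqrt{\log t}$.
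\end{abstract}

\section*{Introduction}

We study the long-time behaviour of an incompressible viscous fluid which fills the plane and whose density tends to one at infinity. With unit viscosity, its density $\rho\geq0$, velocity $u$ and pressure $p$ obey
\begin{equation}\label{INS}
\partial_t\rho+\dv(\rho u)=0,\qquad \rho\,\dot u=\Delta u-\nabla p,\qquad \dv u=0,
\end{equation}
where $\dot u=\partial_tu+u\cdot\nabla u$. Set $a=\rho-1$, $f=a\,\dot u$ and $x^\perp=(-x_2,x_1)$. The vorticity $\omega=\partial_1u_2-\partial_2u_1$ satisfies
\begin{equation}\label{vort}
\partial_t\omega+\dv(u\,\omega)-\Delta\omega=\dv f^\perp,\qquad u=\BS\omega,\qquad K_{BS}(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
The \emph{Oseen vortex} of circulation $\alpha\in\R$ is the solution $\rho\equiv1$, $\omega=\alpha\,\omega^G$, $u=\alpha\,u^G$, where $\omega^G=t^{-1}G(x/\sqrt t)$, $u^G=t^{-1/2}v^G(x/\sqrt t)$ and
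\[
G(\xi)=\frac1{4\pi}e^{-|\xi|^2/4},\qquad v^G(\xi)=\frac{\xi^\perp}{2\pi|\xi|^2}\big(1-e^{-|\xi|^2/4}\big).
\]

For homogeneous fluids, Th.~Gallay and C.E.~Wayne \cite{GW} showed that these vortices attract all solutions with integrable vorticity. For localized data they also found the optimal rate, and improved it by moving the centre of the vortex. For variable density, global well-posedness with rough data is now well understood at finite energy, see \cite{PZZ,DM,PT,HSWZ,D25}. A flow with non-zero circulation, however, has infinite energy. Stability of Oseen vortices has been obtained around an obstacle \cite{GM} and around a moving disk \cite{FH}, under smallness conditions. For system \eqref{INS} the reference result, and to our knowledge the best one in the literature, is due to L.M.~Rodrigues \cite{Rod}.

To state it, we prescribe the data at $t=1$ and use the self-similar variables $\tau=\log t$, $\xi=x/\sqrt t$. We regard
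\[
w=t\,\omega,\qquad v=t^{1/2}u,\qquad b=a,\qquad F=t^{3/2}f
\]
as functions of $(\tau,\xi)$. The perturbations $\tw=w-\alpha G$ and $\tv=v-\alpha v^G$ satisfy
\begin{equation}\label{pert}
\partial_\tau\tw=(\cL-\alpha\Lambda)\tw+\dv(F^\perp-\tv\,\tw),
\end{equation}
where $\cL g=\Delta g+\frac12\xi\cdot\nabla g+g$ and $\Lambda g=\dv\big(v^Gg+(\BS g)\,G\big)$. As in \cite{Rod}, $|g|_p$ is the $L^p$-norm, and $\wn gp=|G^{-1/2}g|_p$ is the norm of the weighted space $L^p_w$.

Theorem~1 of \cite{Rod} reads as follows. Fix $\alpha$, $0<s<1$ and $0<\gamma<\frac12$. Assume that $1/\rho_0-1\in H^{s+2}$ has its gradient in a suitable $L^q_w$, and that $\tw_0\in H^s$ has zero mean. If these two functions have a sufficiently small size $\varepsilon$, in $L^2_w\cap L^\infty_w$ and in $L^2_w$ respectively, then there is a unique global solution and $\wn{\tw(\tau)}2\leq K\varepsilon e^{-\gamma\tau}$.

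We consider any $\rho_0=1+a_0\geq0$ with $a_0\in L^\infty_w$, and any $\omega_0\in L^2_w$. We set $u_0=\BS\omega_0$ and
\[
\alpha=\int\omega_0,\qquad m=\int\big(x\,\omega_0+a_0u_0^\perp\big),\qquad
\mu=\int\big(|x|^2\omega_0-2a_0\,x^\perp\!\cdot u_0\big)-4\alpha .
\]
By a \emph{solution} we mean a pair $(\rho,u)$ which solves \eqref{INS} for $t>1$, with $\rho\geq0$ bounded, such that for all $1<s<T$
\begin{gather*}
\rho-1\in C([1,T];L^2),\qquad \partial_tu\in L^2(s,T;L^2),\\
u-\alpha u^G\in L^\infty(1,T;H^1)\cap L^2(1,T;H^2),
\end{gather*}
and such that $\rho(1)=\rho_0$ and $|\sqrt{\rho_0}\,(u(t)-u_0)|_2\to0$ as $t\to1$.

\begin{theorem}\label{T1}
For every $R>0$ there exists $K>0$ with the following property. If $\varepsilon:=\wn{a_0}\infty+\wn{\omega_0-\alpha G}2$ satisfies $|\alpha|+\varepsilon\leq R$, then \eqref{INS} has a unique global solution, and
\begin{equation}\label{rate}
\wn{w(\tau)-\alpha G}2\leq K\,\varepsilon\,e^{-\tau/2},\qquad\tau>0 .
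\end{equation}
Moreover, for every $\gamma<1$,
\begin{equation}\label{first}
\wn{w(\tau)-\alpha G+e^{-\tau/2}\,m\cdot\nabla G}2\leq C(R,\gamma)\,e^{-\gamma\tau},\qquad\tau>0.
\end{equation}
\end{theorem}

Our second result describes the density. Let $X(t,y)$ be the flow of $u$, with $X(1,y)=y$, and let $\Phi_\tau$ be the flow of the rigid vector field
\[
V(x)=\tfrac1{8\pi}\,(\alpha x-m)^\perp .
\]
If $\alpha\neq0$, $\Phi_\tau$ is the rotation of angle $\Omega\tau$ around $x_*$, where $\Omega=\alpha/8\pi$ and $x_*=m/\alpha$. If $\alpha=0$, it is a translation.

\begin{theorem}\label{T2}
In the setting of Theorem~\ref{T1}, the maps $X(t,\cdot)$ and their inverses are Lipschitz, with a constant which depends only on $R$. There is an area-preserving $C^1$-diffeomorphism $Y_\infty$ of $\R^2$ such that $Y(t,\cdot):=\Phi_{\log t}^{-1}\circ X(t,\cdot)$ satisfies, for every $\gamma<\frac12$,
\[
|Y(t,y)-Y_\infty(y)|+|\nabla Y(t,y)-\nabla Y_\infty(y)|\leq C(R,\gamma)\,(1+|y|)^3\,t^{-\gamma}.
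\]
In particular $a(t)\circ\Phi_{\log t}\to a_\infty:=a_0\circ Y_\infty^{-1}$ in $L^p$, for $1\leq p<\infty$.
\end{theorem}

When $\alpha\neq0$, the conservation laws single out one shifted vortex,
\[
\omega_*(t,x)=\alpha\,\omega^G(t+t_*,x-x_*),\qquad t_*=\tfrac14\big(\mu/\alpha-|x_*|^2\big).
\]
We write $w_*$ for $t\,\omega_*$ in self-similar variables, and $g^{\rm odd}(\xi)=\frac12(g(\xi)-g(-\xi))$. The number $\sigma(\alpha)$ below is a spectral gap of $\cL-\alpha\Lambda$, defined in Section~\ref{sec:lin}. It is larger than $1$ for all $\alpha\neq0$, and equal to $2$ when $|\alpha|$ is large.

\begin{theorem}\label{T3}
Assume in addition that $\alpha\neq0$. Set $B(x)=\Omega\,(x-x_*)^\perp+\Omega^2(x-x_*)$ and $\kappa=\frac1{\sqrt2}\,|\int a_\infty B\,|$. The following holds as $t=e^\tau\to\infty$.
\begin{enumerate}
\item $\wn{w-w_*}2=O(e^{-\gamma\tau})$ for every $\gamma<\min(\sigma(\alpha),\frac32)$.
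\item We have
\[
\wn{(w-w_*)^{\rm odd}}2=\kappa\,\sqrt\tau\,e^{-3\tau/2}+O(e^{-3\tau/2}).
\]
If $\sigma(\alpha)>\frac32$, in particular if $|\alpha|$ is large, the same formula holds for $w-w_*$ itself.
\item Let $W$ solve $-\Delta W=\curl(a_\infty B)$ with $\nabla W\in L^2$. Then
\[
t^2\,\nabla\big[(\omega-\omega_*)(t)\circ\Phi_{\log t}\big]\longrightarrow\nabla W\quad\text{in }L^2,
\]
and $\nabla W=0$ if and only if $\rho_0\equiv1$.
\end{enumerate}
\end{theorem}

A few comments are in order.
\begin{enumerate}
\item Estimate \eqref{rate} is that of \cite{Rod} at the endpoint $\gamma=\frac12$, with no smallness, no regularity assumption and no positive lower bound on the density. The exponent is optimal, since \eqref{first} gives $e^{\tau/2}\wn{\tw}2\to|m|/\sqrt2$. Note that $m\neq0$ in general, even when only the density is perturbed.

\item As observed in \cite{Rod}, the density perturbation cannot decay. Theorem~\ref{T2} shows that it is not mixed either. For instance $|\nabla\rho(t)|_p\leq C|\nabla\rho_0|_p$ for all times, although $|\nabla u|_\infty$ is not integrable in time when $\alpha\neq0$. At finite energy, uniformly $C^1$ flows were obtained by R.~Danchin \cite{D25}. S.~\v Skondri\'c and A.~Violini \cite{SV} proved that a patch surrounded by vacuum converges up to a uniform translation.

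\item By part 3 of Theorem~\ref{T3}, every inhomogeneity leaves a trace of exact order $t^{-2}$ in $\nabla\omega$. The constant $\kappa$ in part 2 vanishes only if $\int a_\infty(x-x_*)=0$. Data with $\kappa\neq0$ are given at the end of the paper.

\item The constant $K$ comes from a compactness argument and is not explicit. When $\alpha=0$ we do not go beyond \eqref{first}.
\end{enumerate}

The proof rests on a comparison of scales. An energy estimate of the type introduced by Th.~Gallay and Y.~Maekawa \cite{GM} gives the scale-invariant bounds up to powers of $\log t$. On the other hand, $b$ lives on a set of area $1/t$, which gains a power of $t$. This gain absorbs the logarithms and replaces the smallness of $b$ in $L^\infty$. To reach the endpoint and go beyond it, we show that on this set the acceleration $\dot u$ is close to that of the vortex, which vanishes at the centre.

After a preliminary section, we estimate successively the velocity, the density and the vorticity. The theorems are proved in the last section.

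\section{Preliminaries}

Unless otherwise stated, constants $C,c>0$ depend only on $R$ and on the exponents involved. For $p\in\{2,\infty\}$ we write $h\in\cO_p(\gamma)$ if, for every $\gamma'<\gamma$, the norm of $e^{\gamma'\tau}h(\tau)$ in $L^p(1,\infty)$ is bounded by such a constant. Thus $\cO_\infty(\gamma)\subset\cO_2(\gamma)$ and $\cO_\infty(\gamma_1)\,\cO_p(\gamma_2)\subset\cO_p(\gamma_1+\gamma_2)$. Bounds on $\dot u$ are meant for almost every time. Those on $\nabla\omega$ extend to all times by weak continuity.

\subsection{Biot-Savart kernel}

We use the following classical bounds, where $0<\theta\leq\frac12$:
\begin{gather}
|\BS g|_4\leq C|g|_{4/3},\qquad |\BS g|_\infty^2\leq C|g|_1|\nabla g|_2,\label{BS1}\\
|\BS g|_\infty\leq C\wn g2^{1-\theta}|\nabla g|_2^\theta,\label{BS2}\\
|\BS g|_{H^1}\leq C\wn g2\quad\text{if }\textstyle\int g=0.\label{BS3}
\end{gather}
The first one is the Hardy-Littlewood-Sobolev inequality. The second and the last follow from $|\widehat{\BS g}(k)|=|\hat g(k)|/|k|$. For \eqref{BS2}, combine $|\BS g|_\infty^2\leq C|g|_p|g|_{p'}$, $1<p<2$, from \cite[Proposition~1]{Rod}, with the Gagliardo-Nirenberg inequality.

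\subsection{Pressure estimates}

If $\Delta u-\nabla p=h$ and $\dv u=0$, then
\begin{equation}\label{Stokes}
|\nabla^2u|_q+|\nabla p|_q\leq C|h|_q,\qquad1<q<\infty.
\end{equation}
The div-curl lemma \cite{CLMS} and the embedding $\dot H^1\subset BMO$ give, for $\dv u=0$,
\begin{equation}\label{divcurl}
\Big|\int p\ \partial_iu_j\,\partial_jg_i\Big|\leq C\,|\nabla p|_2|\nabla u|_2|\nabla g|_2 .
\end{equation}
Finally, $\int|g|^2\leq\int\rho|g|^2+|a|_2|g|_4^2$ and $|g|_4^2\leq C|g|_2|\nabla g|_2$. Hence, as long as $|a|_2\leq C$,
\begin{equation}\label{poinc}
|g|_{H^1}^2\leq C\Big(\int\rho|g|^2+|\nabla g|_2^2\Big).
\end{equation}
This is how we deal with vacuum.

\subsection{Linearized operator}\label{sec:lin}

We recall some facts from \cite{GW}, see also \cite[Section~2]{LWZ}. On $L^2_w$ the operator $\cL$ is self-adjoint with eigenvalues $-n/2$, $n\geq0$. The corresponding eigenspaces are spanned by the derivatives of $G$ of order $n$. The quadratic form of $-\cL$ is $D(g)=\int G\,|\nabla(g/G)|^2$. Its domain $\cV=\{g:\nabla g,\ (1+|\xi|)g\in L^2_w\}$ is compactly embedded in $L^2_w$. If $\int g=0$, then $\wn g2^2\leq2D(g)$ and $|g|_{\cV}^2\leq CD(g)$.

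The operator $\Lambda:\cV\to L^2_w$ is bounded and skew-symmetric, and it vanishes on $G$, $\partial_1G$, $\partial_2G$ and $\Delta G$. Therefore any solution $g\in L^2_{loc}(\cV)$ of
\begin{equation}\label{lin}
\partial_\tau g=(\cL-\alpha\Lambda)g+\dv H,\qquad H\in L^2_{loc}(L^2_w),
\end{equation}
satisfies
\begin{equation}\label{energy}
\frac d{d\tau}\wn g2^2+2D(g)\leq2\,\wn H2\,D(g)^{1/2}.
\end{equation}

The semigroup $S(\tau)$ generated by $\cL-\alpha\Lambda$ is analytic and compact. It preserves parity, and commutes with the orthogonal projection $\Pi$ onto
\[
\cH=\{G,\partial_1G,\partial_2G,\Delta G\}^\perp=\Big\{g:\ \int g=0,\ \int\xi\,g=0,\ \int|\xi|^2g=0\Big\}.
\]
The norm of $g-\Pi g$ is controlled by these moments of $g$. Let $-\sigma(\alpha)$ be the largest real part of an eigenvalue of $\cL-\alpha\Lambda$ in $\cH$, and define $\sigma^{\rm odd}(\alpha)$ likewise on the odd functions of $\cH$.

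\begin{lemma}\label{Lspec}
We have $\sigma(\alpha)\geq1$. If $\alpha\neq0$, then $\sigma(\alpha)>1$ and $\sigma^{\rm odd}(\alpha)>\frac32$. If $|\alpha|$ is large, then $\sigma(\alpha)=2$.
\end{lemma}

\begin{proof}
The bounds on $\sigma$ are known. We recall the argument, which also applies to $\sigma^{\rm odd}$. Let $n=2$ on $\cH$, and $n=3$ on its odd part. There $D(g)\geq\frac n2\wn g2^2$, so that every eigenvalue satisfies $\operatorname{Re}\lambda\leq-n/2$.

In case of equality, the eigenfunction $g=qG$ lies in the $n$-th eigenspace of $\cL$, and $\alpha\Lambda g=-(\lambda+\frac n2)g$. Here $q$ is a polynomial of degree $n$, with leading part $q_n$. Since $\BS g=O(|\xi|^{-2})$,
\[
G^{-1}\Lambda g=\frac{\xi^\perp\cdot\nabla q_n}{2\pi|\xi|^2}+o(|\xi|^{n-2}),\qquad|\xi|\to\infty .
\]
Comparing growth rates gives $\lambda=-n/2$ and then, if $\alpha\neq0$, that $q_n$ is radial. This is impossible for $n=3$. For $n=2$ it makes $g$ a multiple of $\Delta G\notin\cH$.

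On the radial functions of $\cH$ we have $\Lambda=0$, and the first eigenvalue is $-2$. On their orthogonal complement in $\cH$, which is $(\ker\Lambda)^\perp$, the real part of the spectrum tends to $-\infty$ as $|\alpha|\to\infty$, by \cite{Mae,LWZ}.
\end{proof}

\begin{lemma}\label{Llin}
Let $g$ solve \eqref{lin} for $\tau\geq\tau_0$, with $\int_\tau^{\tau+1}\wn H2^2=O(e^{-2\gamma\tau})$. If $\gamma<\sigma(\alpha)$, then $\wn{\Pi g}2=O(e^{-\gamma\tau})$, uniformly in $\alpha$ when $\gamma<1$. If $\gamma<\sigma^{\rm odd}(\alpha)$, the same bound holds for $\Pi g^{\rm odd}$.
\end{lemma}

\begin{proof}
By \eqref{energy}, $\wn{g(\tau+s)-S(s)g(\tau)}2^2\leq\int_\tau^{\tau+1}\wn H2^2$ for $0\leq s\leq1$. We iterate this bound. Since $S$ is compact, $\|S(s)\Pi\|\leq Ce^{-\gamma's}$ for every $\gamma'<\sigma(\alpha)$, and similarly on odd functions. Moreover $\|S(s)\Pi\|\leq e^{-s}$ for all $\alpha$.
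\end{proof}

\section{Velocity equation}

We first work with smooth solutions of finite energy. Let $\rho_0^n-1$ be a mollification, at scale $1/n$, of $(1-\frac1n)\mathbf 1_{|x|<n}\,a_0$. Let $u_0^n$ be the sum of $\alpha(u^G(1)-u^G(n))$ and of the mollification of $u_0-\alpha u^G(1)\in H^1$. Then $\rho^n_0-1$ and $u_0^n$ belong to $H^\infty$, and $\rho_0^n\geq1/n$. For such data \eqref{INS} has a global solution with $\rho-1$, $u$, $\nabla p$ smooth in time with values in $H^\infty$, see \cite{D04}. As $a$ has compact support, we may normalize $p$ so that $p,\partial_tp\in L^4$. The norms $|a(t)|_q$ are conserved and bounded uniformly in $n$.

\begin{prop}\label{Pvel}
Let $T\geq2$. For $n$ large, these solutions satisfy the following bounds.
\begin{enumerate}
\item On $(1,T)$, the norms of $u-\alpha u^G+\alpha u^G(n)$ in $L^\infty H^1\cap L^2H^2$, of $\sqrt\rho\,\dot u$ in $L^2L^2$, of $\sqrt{t-1}\,\dot u$ in $L^2H^1$, and of $\nabla u$ in $L^1L^\infty$ are at most $C_T$.
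\item For $2\leq t\leq T$, with $C$ independent of $T$,
\[
t\big(|u|_\infty^2+|\nabla u|_2^2\big)+t^2\Big(|\sqrt\rho\,\dot u|_2^2+|\nabla^2u|_2^2+\int_t^{2t}|\nabla\dot u|_2^2\Big)\leq C(\log t)^3 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Set $E=|\nabla u|_2^2=|\omega|_2^2$ and $I=\int\rho|\dot u|^2$.

{\bf Step 1: energy.} Following the idea of \cite{GM}, we compare $u$ with a vortex frozen at the final time. Let $n\geq T$, $\bar u=\alpha(u^G(T)-u^G(n))$ and $\phi=u-\bar u$. Then
\[
\frac12\frac d{dt}\int\rho|\phi|^2+|\nabla\phi|_2^2=-\int\rho\,\big((\phi+\bar u)\cdot\nabla\bar u\big)\cdot\phi-\int\nabla\bar u:\nabla\phi .
\]
We have $|\nabla\bar u|_\infty+|\bar u\cdot\nabla\bar u|_2+|\nabla\bar u|_2^2\leq C/T$, and $|\phi(1)|_2^2\leq C\log T$ by Plancherel's theorem. Gronwall's lemma gives
\begin{equation}\label{log}
\sup_{[1,T]}\int\rho|\phi|^2+\int_1^TE\leq C\log T.
\end{equation}

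{\bf Step 2: acceleration.} We use the method of D.~Hoff \cite{Hoff}, in the form given for \eqref{INS} in \cite{LSZ}. Note that $\dv\dot u=\partial_iu_j\partial_ju_i$, and set $J=\int p\,\dv\dot u$. Testing \eqref{INS} with $\dot u$ gives $\frac12E'+I=J$. By \eqref{Stokes} and \eqref{divcurl}, $|J|\leq CI^{1/2}E$. Hence
\begin{equation}\label{H1}
E'+I\leq CE^2 .
\end{equation}
Applying $\partial_t+u\cdot\nabla$ to the momentum equation gives
\[
\rho\,\ddot u_j=\Delta\dot u_j-\partial_i(\partial_iu_k\partial_ku_j)-\partial_k(\partial_iu_k\partial_iu_j)-\partial_j\dot p+\partial_ju_k\partial_kp .
\]
We test with $\dot u$. Since $\operatorname{tr}\big((\nabla u)^3\big)=0$ in dimension two, $J'=\int\dot p\,\dv\dot u+2\int p\,\partial_iu_j\partial_j\dot u_i$. Therefore
\[
\big(\tfrac12I-J\big)'+|\nabla\dot u|_2^2\leq C|\nabla u|_4^2|\nabla\dot u|_2-3\int p\,\partial_iu_j\partial_j\dot u_i\leq C(EI)^{1/2}|\nabla\dot u|_2 .
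\]
For $C_1$ large, $Q=I-2J+C_1E^2$ is comparable to $I+E^2$, and
\begin{equation}\label{H2}
Q'+|\nabla\dot u|_2^2\leq CEQ .
\end{equation}

By \eqref{log} and \eqref{H1}, $\sup E+\int I\leq C_T$ on $[1,T]$. Multiplying \eqref{H2} by $t-1$ then bounds $(t-1)Q$ and $\int(t-1)|\nabla\dot u|_2^2$. With \eqref{Stokes}, \eqref{poinc} and
\[
|\nabla u|_\infty\leq C|\nabla u|_2^{1/3}|\nabla^2u|_4^{2/3}\leq C_T|\dot u|_{H^1}^{2/3},
\]
this proves part 1, and part 2 on bounded time intervals.

{\bf Step 3: decay.} From \eqref{vort} we also get
\begin{equation}\label{ens}
E'+|\nabla\omega|_2^2\leq|f|_2^2\leq|a|_4^2|\dot u|_4^2\leq C|\dot u|_2|\nabla\dot u|_2 .
\end{equation}
Let $T$ be large and $n\geq4T$. By \eqref{log} there is $t_0\in[T/2,T]$ with $E(t_0)\leq\lambda:=C_0T^{-1}\log T$. By \eqref{H1}, $E\leq2\lambda$ on $[t_0,t_0+h]$, where $h=c/\lambda\leq T$. Let $t_1\leq4T$ be maximal such that $E\leq4\lambda$ on $[t_0,t_1]$.

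For $s\in[t_0+h,t_1]$, \eqref{H1} gives $\int_{s-h}^sQ\leq C\lambda$. So $Q\leq C\lambda^2$ at some point of $[s-h,s]$, hence also at $s$, by \eqref{H2}. Integrating \eqref{H2} and using \eqref{poinc}, we find on $[t_0+h,t_1]$
\[
\sup Q\leq C\lambda^2,\qquad\int|\nabla\dot u|_2^2\leq CT\lambda^3,\qquad\int|\dot u|_2^2\leq CT\lambda^2 .
\]
Now \eqref{ens} gives $E(t_1)\leq2\lambda+CT\lambda^{5/2}\leq3\lambda$, because $T\lambda^{3/2}\to0$. Thus $t_1=4T$, and the bounds above hold on $[2T,4T]$. The bound on $\nabla^2u$ follows from \eqref{Stokes}. The bound on $u$ follows from $|\phi|_\infty^2\leq C|\phi|_2|\nabla^2\phi|_2$ and from Step 1 on $[1,4T]$.
\end{proof}

We call a solution \emph{regular} if it satisfies the bounds of Proposition~\ref{Pvel} for all $T$, with the term $\alpha u^G(n)$ omitted. Such a solution is constructed in Section~\ref{sec:ex}. In the next two sections we consider regular solutions. By \eqref{poinc} and \eqref{ens}, they satisfy for $t\geq2$
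\begin{equation}\label{fphys}
|u(t)|_\infty\leq Ct^{-1/4},\qquad\int_t^{2t}|f|_1^2\leq Ct^{-3/4},\qquad\int_t^\infty|f|_2^2\leq Ct^{-5/4},
\end{equation}
and, with norms taken in the variable $\xi$,
\begin{equation}\label{scaled}
|v|_\infty+|w|_{H^1}\in\cO_\infty(0),\qquad|t^{3/2}\dot u|_{H^1}\in\cO_2(0).
\end{equation}

\section{Density equation}

The gradient $\nabla u$ is continuous in $x$ for almost every $t$, and belongs to $L^1_{loc}L^\infty$. So $X(t,\cdot)$ is an area-preserving $C^1$-diffeomorphism, and $a(t,X(t,y))=a_0(y)$. As $u^G$ is orthogonal to $x$,
\begin{equation}\label{disp}
d(t):=\sup_y\big|\,|X(t,y)|-|y|\,\big|\leq\int_1^t|u-\alpha u^G|_\infty .
\end{equation}

\begin{prop}\label{Pdens}
\begin{enumerate}
\item For $1\leq t\leq e$ we have $\wn b\infty\leq C\varepsilon$, and the set $\{\rho<\frac12\}$ lies in a ball of radius $C$. This set is empty if $\varepsilon\leq1$.
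\item If $d(t)\leq C\sqrt t$, then for $t\geq e$, $k\geq0$ and $1\leq p\leq\infty$,
\[
\wn{|\xi|^kb}p\leq C\varepsilon\,(1+d(t))^k\,t^{-k/2-1/p}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We have $|a_0(y)|\leq\frac\varepsilon2e^{-|y|^2/8}$ and, for $0<\theta<t$,
\[
\frac{|X(t,y)|^2}t\leq\frac{|y|^2}\theta+\frac{d(t)^2}{t-\theta}.
\]
For part 1, take $\theta=1$ and note that $d(t)^2\leq C(t-1)$ by \eqref{disp}. For part 2, take $\theta=2$. This gives $e^{|x|^2/8t}|a(t,x)|\leq C\varepsilon e^{-|y|^2/16}$ at $x=X(t,y)$. It remains to integrate, using $d\xi=t^{-1}dy$.
\end{proof}

\section{Vorticity equation}

\subsection{Global estimate}

\begin{prop}\label{Pglob}
We have $d(t)\leq C\sqrt t$ and $\wn F2\in\cO_2(\frac12)$. Moreover
\[
\sup_{\tau>0}\wn{w(\tau)}2+\sup_{\tau\geq1}\int_\tau^{\tau+1}\big(|w|_{\cV}^2+|v|_\infty^2\big)\leq C .
\]
\end{prop}

\begin{proof}
{\bf Step 1: weighted inequality.} Let $\beta=\min(|x|^2/4t,\,k)$, so that $\partial_t\beta=-|\nabla\beta|^2$. Testing \eqref{vort} with $2e^\beta\omega$ gives
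\begin{multline*}
\frac d{dt}\int e^\beta\omega^2+\int e^\beta\big(|\nabla\omega|^2+|\nabla\omega+\omega\nabla\beta|^2\big)\\
=\int e^\beta\big(\omega^2u\cdot\nabla\beta-2f^\perp\cdot(\nabla\omega+\omega\nabla\beta)\big).
\end{multline*}
We apply Young's inequality and let $k\to\infty$. On any interval where $F\in L^2L^2_w$, it follows that $w$ remains in $L^2_w$ and that
\begin{equation}\label{weighted}
\frac d{d\tau}\wn w2^2+c\,|w|_{\cV}^2\leq C(1+|v|_\infty^2)\wn w2^2+C\wn F2^2 .
\end{equation}

For $1\leq t\leq e$, take a smooth function $\chi$ which vanishes on the ball of Proposition~\ref{Pdens} and equals $1$ outside a larger ball. On its support $|f|\leq C|a|\sqrt\rho\,|\dot u|$. Hence $\chi\omega$ solves \eqref{vort} with drift $u$, initial value $\chi\omega_0$, force $\chi f$, and an additional compactly supported source which is bounded in $L^2L^2$. The computation above applies to $\chi\omega$. Since $|\omega|_2\leq C$, we get $\wn w2\leq C$ for $0<\tau\leq1$. If $\varepsilon\leq1$, no cut-off is needed, $w\in L^2(0,1;\cV)$, and
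\begin{equation}\label{Finit}
\int_0^1\wn F2^2\leq C\varepsilon^2 .
\end{equation}

{\bf Step 2: bound in $L^1$.} The evolution operator $\Gamma(t,s)$ of $\partial_t+\dv(u\,\cdot)-\Delta$ is a contraction in $L^1$. By \eqref{fphys} and Duhamel's formula around the heat semigroup, $|\Gamma(t,s)\dv h|_1\leq C(t-s)^{-1/2}|h|_1$ if $s\geq e$ and $t-s\leq c\sqrt s$. By contraction, for all $t>s\geq e$,
\[
|\Gamma(t,s)\dv h|_1\leq C\big((t-s)^{-1/2}+s^{-1/4}\big)|h|_1 .
\]
A dyadic summation of \eqref{fphys} gives $\int_e^\infty s^{-1/4}|f|_1\,ds\leq C$. Therefore
\[
|\omega(t)|_1\leq C+C\int_{\max(e,t/2)}^t(t-s)^{-1/2}|f(s)|_1\,ds .
\]
Young's convolution inequality and \eqref{fphys} yield $\int_T^{2T}|\omega|_1^2\leq CT$ for $T\geq e$.

{\bf Step 3: removal of the logarithms.} Let $\bar E(t)=E(t)+\int_t^\infty|f|_2^2$, so that $\bar E'\leq-|\nabla\omega|_2^2$. Suppose that $T$ is large and $\bar E(2T)>1/T$. Then $E\geq\bar E/2$ on $[T,2T]$, by \eqref{fphys}. Nash's inequality $E\leq C|\omega|_1|\nabla\omega|_2$ gives
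\[
1/\bar E(2T)\geq c\int_T^{2T}|\omega|_1^{-2}\geq cT .
\]
So in all cases $\bar E(t)\leq C/t$. Hence $|w|_2\leq C$ and $\int_T^{2T}|\nabla\omega|_2^2\leq C/T$. By \eqref{BS1} and Step 2, $\int_T^{2T}|u|_\infty^2\leq C$. This is the claimed bound on $v$, and it implies $d(t)\leq C\sqrt t$.

Proposition~\ref{Pdens} and Sobolev's embedding now give $\wn F2\leq Ct^{-1/p}|t^{3/2}\dot u|_{H^1}$ for all $p>2$. By \eqref{scaled}, $\wn F2\in\cO_2(\frac12)$. Finally, for any $L>0$,
\[
\wn{|\xi|w}2^2\geq L^2\wn w2^2-C_L|w|_2^2 .
\]
We insert this in \eqref{weighted} with $L$ large. Since $\int_\tau^{\tau+1}|v|_\infty^2\leq C$, Gronwall's lemma bounds $\wn w2$, and then $\int_\tau^{\tau+1}|w|_{\cV}^2$.
\end{proof}

Observe that $\int\omega(t)=\alpha$, because $\omega(t)\in L^2_w$ and $u-\alpha u^G\in L^2$.

\subsection{Estimate for convergence}

\begin{prop}\label{Pconv}
We have $\wn\tw2+|\tv|_\infty\in\cO_\infty(\frac12)$ and $1+d\in\cO_\infty(0)$.
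\end{prop}

\begin{proof}
We claim that $\int_\tau^{\tau+1}\wn\tw2^2\to0$ as $\tau\to\infty$, uniformly with respect to the data. Take any sequence of regular solutions $w_n$, with circulations $\alpha_n\to\alpha$, and any $\tau_n\to\infty$. By Proposition~\ref{Pglob} the functions $w_n(\tau_n+\cdot)$ are locally bounded in $L^2\cV$, and their time derivatives are locally bounded in $L^2\cV'$. By the Aubin-Lions lemma, a subsequence converges in $L^2_{loc}(\R;L^2_w)$. The limit is bounded in $L^2_w$, has integral $\alpha$, and solves the homogeneous equation, since the forces tend to zero.

In the original variables, this limit is a solution of the homogeneous vorticity equation for $t>0$, continuous in $L^1\cap L^\infty$ by parabolic regularity. It is bounded in $L^1$ and tends weakly to $\alpha\delta_0$ as $t\to0$. The only such solution is $\alpha\,\omega^G$, by \cite{GW} and \cite[Theorem~1.1]{GGL}. This proves the claim.

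By \eqref{BS2}, $|\tv|_\infty\leq CD(\tw)^{1/2}$. Fix $0<\theta<1$. By \eqref{pert} and \eqref{energy}, as long as $\wn\tw2\leq c\,\theta$,
\[
\frac d{d\tau}\wn\tw2^2+(1-\theta)\wn\tw2^2\leq\theta^{-1}\wn F2^2 .
\]
By the claim, there is a time, bounded in terms of $R$ and $\theta$, at which both $\wn\tw2$ and $\int_\tau^\infty\wn F2^2$ are so small that this condition persists forever. As $\wn F2\in\cO_2(\frac12)$, we obtain $\wn\tw2^2\leq Ce^{-(1-\theta)\tau}$. The bound on $\tv$ follows from \eqref{BS2} with a small exponent and \eqref{scaled}. The bound on $d$ follows from \eqref{disp}.
\end{proof}

\subsection{Estimate of the acceleration}

Let $U(t,x)=\alpha\,u^G(t+t_*,x-x_*)$, where for the moment $t_*$ and $x_*$ are arbitrary. Its acceleration is $A=\partial_tU+U\cdot\nabla U$. We denote by $w_*$, $v_*$ and $F_*$ the functions $t\curl U$, $t^{1/2}U$ and $t^{3/2}aA$ in self-similar variables. When $(t_*,x_*)\neq(0,0)$, the next statement refers to large $\tau$ and its constants depend on $(t_*,x_*)$.

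\begin{prop}\label{Pacc}
Let $\frac12\leq\gamma\leq\frac32$ and assume that $\wn{w-w_*}2\in\cO_\infty(\gamma)$. Then
\begin{gather*}
\wn{F_*}2\in\varepsilon\,\cO_\infty(1),\qquad\wn{F-F_*}2\in\varepsilon\,\cO_2(\gamma+\tfrac12),\\
t\,|\rho\,(\dot u-A)|_{L^2(dx)}\in\cO_\infty(\gamma),\qquad|\nabla(v-v_*)|_\infty\in\cO_2(\tfrac12).
\end{gather*}
\end{prop}

\begin{proof}
On bounded time intervals the statement follows from Propositions~\ref{Pvel} and~\ref{Pdens}. Let $T$ be large. We replace $(\rho,u,U)$ by $(\rho,\sqrt T\,u,\sqrt T\,U)(Tt,\sqrt T\,x)$, keep the same names, and work on $1\leq t\leq4$. Norms in $x$ are then comparable to norms in $\xi$. In this proof $\lesssim$ denotes an inequality up to a factor $C_\eta T^\eta$, for every $\eta>0$.

Set $\phi=u-U$ and $\delta=T^{-\gamma}$. The fields $U$, $A$ and their derivatives are bounded, and $A$, $\partial_tA$ vanish at $x_*/\sqrt T$. By \eqref{BS3}, \eqref{scaled} and Propositions~\ref{Pdens} and~\ref{Pconv},
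\begin{gather}
|u|_\infty+|\nabla u|_{H^1}\lesssim1,\qquad|\phi|_{H^1}\lesssim\delta,\qquad|u|+|A|+|\partial_tA|\lesssim|x|+T^{-1/2},\label{R1}\\
\big|\,e^{|x|^2/8t}\,(|x|+T^{-1/2})^k\,a\,\big|_p\lesssim\varepsilon\,T^{-k/2-1/p}.\label{R2}
\end{gather}
This gives the bound on $F_*$.

Let $\psi=\partial_t\phi$ and $N=u\cdot\nabla\phi+\phi\cdot\nabla U$. Then $\dot u-A=\psi+N$, and
\begin{equation}\label{eqphi}
\rho\,(\psi+N)+aA=\Delta\phi-\nabla\widetilde p
\end{equation}
for some pressure $\widetilde p$. Set $\cE=\int\rho|\psi|^2$ and $\cN=|\psi|_{H^1}$. We use \eqref{R2} with $p$ close to $1$, together with $H^1\subset L^{p'}$, and also with $p=2$. This gives
\begin{equation}\label{forces}
\int|a|\,\big(|A|+|\partial_tA|+|u|\big)\,|\psi|+\int|a|\,|u|\,|A|\,|\nabla\psi|\lesssim T^{-3/2}\cN\leq\delta\cN .
\end{equation}
As $|N|_2\lesssim\delta$, testing \eqref{eqphi} with $\psi$ yields
\begin{equation}\label{Ebound}
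\cE\lesssim\delta\,\cN .
\end{equation}
By \eqref{Stokes} and $|aA|_2\lesssim T^{-1}$,
\begin{equation}\label{Nbound}
|N|_{H^1}\lesssim|\phi|_{H^2}\lesssim\cE^{1/2}+\delta+T^{-1}.
\end{equation}

We now differentiate \eqref{eqphi} in time and test with $\psi$. Since $\partial_t\rho=-\dv(\rho u)=-\dv(au)$,
\[
\tfrac12\cE'+|\nabla\psi|_2^2=-\int\rho\,(u\cdot\nabla\psi+\partial_tN)\cdot\psi-\int au\cdot\nabla\big((N+A)\cdot\psi\big)-\int a\,\partial_tA\cdot\psi .
\]
To justify this identity, one takes difference quotients in time in \eqref{eqphi} and tests with the difference quotient of $\phi$. All terms converge, because $\psi\in L^2H^1$, $\phi\in L^\infty H^2$ and $\rho u$ is bounded.

We have $\partial_tN=\psi\cdot\nabla u+u\cdot\nabla\psi+\partial_tU\cdot\nabla\phi+\phi\cdot\nabla\partial_tU$, so that $|\partial_tN|_2\lesssim\cN+\delta$. The terms containing $A$ are bounded by \eqref{forces}. The remaining one is at most
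\[
C|au|_4|N|_{H^1}\,\cN\lesssim T^{-3/4}\big(\cE^{1/2}+\delta+T^{-1}\big)\,\cN .
\]
With \eqref{poinc} we arrive at $\cE'+c\,\cN^2\lesssim(\cE^{1/2}+\delta)\,\cN$. By \eqref{Ebound} and Young's inequality, $\cE'+\frac c2\cN^2\lesssim\delta^2$. We multiply by $(t-1)^2$ and absorb the term $2(t-1)\cE$ using \eqref{Ebound} again. This gives
\[
\sup_{[2,4]}\cE+\int_2^4\cN^2\lesssim\delta^2,
\]
hence the bound on $\rho(\dot u-A)$.

To bound $F-F_*$, write $a(\dot u-A)=a\,(\psi+\phi\cdot\nabla U)+au\cdot\nabla\phi$. For the first term, use \eqref{R2} with $k=0$ and $p>2$ close to $2$. For the second, use it with $k=1$ and $p=\infty$. The weighted norm of the sum is $\lesssim\varepsilon\,T^{-1/2}(\cN+\delta)$. Finally, by \eqref{Stokes}, \eqref{eqphi} and \eqref{Nbound},
\[
|\nabla\phi|_\infty\leq C\big(|\nabla\phi|_2+|\nabla^2\phi|_4\big)\lesssim\cN+\delta+T^{-3/4}.\qedhere
\]
\end{proof}

\subsection{Conserved quantities}

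\begin{lemma}\label{Lcons}
For all $t>1$,
\[
\int\big(x\,\omega+a\,u^\perp\big)=m,\qquad\int\big(|x|^2\omega-2a\,x^\perp\!\cdot u\big)=\mu+4\alpha t .
\]
\end{lemma}

\begin{proof}
Since $f=\partial_t(au)+\dv(a\,u\otimes u)$, equation \eqref{vort} gives for a test function $q$
\[
\frac d{dt}\int\big(\omega q-a\,u\cdot\nabla^\perp q\big)=\int\omega\,(u\cdot\nabla q+\Delta q)-\int a\,u\cdot(u\cdot\nabla)\nabla^\perp q .
\]
The integral on the left equals $-\int\rho u\cdot\nabla^\perp q$, so it is continuous at $t=1$. The Gaussian bounds on $\omega$ and $a$ allow us to take $q=x_j$ and $q=|x|^2$. The last integral then vanishes. So do $\int\omega u$ and $\int\omega\,u\cdot x$, by the symmetries of $K_{BS}$.
\end{proof}

\section{Main results}

\subsection{Existence and uniqueness}\label{sec:ex}

\emph{Existence.} Let $(\rho^n,u^n)$ be the solutions of Proposition~\ref{Pvel}. For $1<s<T$, $\partial_tu^n$ is bounded in $L^2(s,T;H^1)$. Along a subsequence, $u^n\to u$ in $C([s,T];L^2_{loc})$ and in $L^2(1,T;L^2_{loc})$, and $\rho^n\rightharpoonup\rho$ weakly-$*$. The limit solves \eqref{INS}, and $\nabla u\in L^1(1,T;L^\infty)$. Hence $\rho=\rho_0\circ X^{-1}$ and $\rho-1\in C([1,T];L^2)$. The conservation of $|\rho^n-1|_2$ shows that $\rho^n-\rho\to0$ strongly in $L^2L^2$. So all the bounds of Proposition~\ref{Pvel} pass to the limit. Moreover
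\[
\frac d{dt}\,|\sqrt{\rho^n}\,(u^n-u_0^n)|_2\leq|\sqrt{\rho^n}\,\dot u^n|_2+C|u^n|_\infty ,
\]
so that $\int\rho\,|u-u_0|^2\leq C(t-1)$ for $t\leq2$. As $u-u_0$ is bounded in $L^4$ and $\rho(t)-\rho_0\to0$ in $L^2$, the initial condition holds. We have obtained a regular solution.

\emph{Uniqueness.} As in \cite{PT,CSV}, we measure the difference of the densities in a negative norm. Let $(\rho_1,u_1)$ be the regular solution and $(\rho_2,u_2)$ any solution with the same data. Set $\delta\rho=\rho_2-\rho_1$ and $\delta u=u_2-u_1$, and work on $[1,T]$. We test the equation $\partial_t\delta\rho+\dv(\delta\rho\,u_1)=-\dv(\rho_2\,\delta u)$ with a function transported by the Lipschitz flow of $u_1$. This gives
\[
\Big|\int\delta\rho(t)\,g\Big|\leq C_T\,|\nabla g|_{4/3}\int_1^t|\delta u|_4
\]
for $g\in C_c^\infty$, hence for $g\in W^{1,4/3}$. We take $g=\dot u_1\cdot\delta u$, for which $|\nabla g|_{4/3}\leq C|\dot u_1|_{H^1}|\delta u|_{H^1}$. Now
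\[
\rho_2(\partial_t+u_2\cdot\nabla)\delta u-\Delta\delta u+\nabla\delta p=-\rho_2\,\delta u\cdot\nabla u_1-\delta\rho\ \dot u_1 .
\]
Testing with $\delta u$ and using \eqref{poinc}, we see that $\mathcal D(t)=\int\rho_2|\delta u|^2+c\int_1^t|\delta u|_{H^1}^2$ satisfies
\[
\mathcal D'\leq C'\big(1+|\nabla u_1|_\infty+(t-1)|\dot u_1|_{H^1}^2\big)\,\mathcal D ,
\]
where $c$ and $C'$ may depend on $T$ and on both solutions. The coefficient is integrable, and $\mathcal D(t)\to0$ as $t\to1$. So $\delta u=0$, and then $\delta\rho=0$.

\subsection{Asymptotic behaviour}

\begin{proof}[End of the proof of Theorem~\ref{T1}]
By Proposition~\ref{Pconv}, Proposition~\ref{Pacc} applies with $U=\alpha u^G$ and $\gamma=\frac12$. It gives
\begin{equation}\label{Fgood}
\wn F2\in\varepsilon\,\cO_2(1),\qquad|\nabla\tv|_\infty\in\cO_2(\tfrac12).
\end{equation}
In \eqref{energy}, with $g=\tw$ and $H=F^\perp-\tv\,\tw$, we use $2\wn H2D^{1/2}\leq2\theta D+\wn H2^2/2\theta$ with $\theta=e^{-\tau/3}$. The function $M=e^\tau\wn\tw2^2$ then satisfies
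\[
M'\leq\big(e^{-\tau/3}+e^{\tau/3}|\tv|_\infty^2\big)M+e^{4\tau/3}\wn F2^2 .
\]
The coefficient of $M$ has integral at most $C$ on $(0,\infty)$. The last term has integral at most $C\varepsilon^2$ on $(1,\infty)$. If $\varepsilon\leq1$, we integrate from $\tau=0$ and use \eqref{Finit}. If $\varepsilon>1$, we integrate from $\tau=1$ and use $M\leq C\leq C\varepsilon^2$ on $(0,1]$. This proves \eqref{rate}.

Next, $\wn H2\in\cO_2(1)$, so that $\wn{\Pi\tw}2\in\cO_\infty(1)$ by Lemma~\ref{Llin}. We have $|u|\leq C|x|/t+t^{-1/2}|\tv|_\infty$. With Propositions~\ref{Pdens} and~\ref{Pconv}, this gives $\int(1+|x|)\,|a|\,|u|\,dx\in\cO_\infty(1)$. By Lemma~\ref{Lcons}, the moments $\int\xi\,\tw-e^{-\tau/2}m$ and $\int|\xi|^2\tw$ belong to $\cO_\infty(1)$. Since $\int\xi\,(m\cdot\nabla G)=-m$, we obtain \eqref{first}.
\end{proof}

\subsection{Motion of the density}

\begin{proof}[Proof of Theorem~\ref{T2}]
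Only the symmetric part of $\nabla u$ stretches the fluid. For the Oseen vortex, this part is bounded by $C|x|^2(t+|x|^2)^{-2}$. Since $d(t)\leq Ct^{1/4}$, its integral along a trajectory is at most
\[
C\int_1^\infty\frac{|y|^2+t^{1/2}}{(t+|y|^2)^2}\,dt\leq C,
\]
uniformly in $y$. Moreover $\int_1^\infty|\nabla(u-\alpha u^G)|_\infty\,dt\leq C$, by Proposition~\ref{Pvel} and \eqref{Fgood}. Hence $|\nabla X|\leq C$. As $\det\nabla X=1$, the inverse matrix is bounded as well.

By \eqref{first}, \eqref{BS2} and \eqref{scaled}, $|v-\alpha v^G+e^{-\tau/2}m\cdot\nabla v^G|_\infty\in\cO_\infty(1)$. Since $v^G(\xi)=\xi^\perp/8\pi+O(|\xi|^3)$, we get for $t\geq e$ and every $\eta>0$
\begin{align}
|u(t,x)-V(x)/t|&\leq C(1+|x|)^3\,t^{-3/2+\eta},\label{rigid}\\
|\nabla u(t,x)-\nabla V/t|&\leq t^{-1}|\nabla\tv|_\infty+C|x|^2t^{-2}.\notag
\end{align}
The maps $\Phi_\tau$ are isometries. So $|\partial_tY|$ and $|\partial_t\nabla Y|$ are bounded by a constant times these two quantities, evaluated at $x=X(t,y)$. Since $|X|\leq|y|+Ct^\eta$, integration over $(t,\infty)$ gives the existence of $Y_\infty$ and the announced rate.

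The limit is $C^1$ and bi-Lipschitz with Jacobian $1$, hence a diffeomorphism of $\R^2$. Finally $a(t)\circ\Phi_{\log t}=a_0\circ Y(t)^{-1}$. Its convergence in $L^p$ is clear if $a_0$ is continuous with compact support. It extends to $a_0\in L^p$ because all the maps preserve area.
\end{proof}

\subsection{Higher-order terms}

\begin{proof}[Proof of Theorem~\ref{T3}]
Here $t$ is large and constants may depend on the solution. We take for $U$ the velocity of $\omega_*$. Theorem~\ref{T2} gives $|X(t,y)|\leq C(1+|y|)$, hence $|a(t,x)|\leq Ce^{-c|x|^2}$. The explicit form of $U$ gives
\begin{equation}\label{AB}
A(t,x)=-t^{-2}B(x)+O\big(t^{-3}(1+|x|)^3\big).
\end{equation}
Thus $h=(aA)^\perp$ satisfies $|h(t,x)|\leq Ct^{-2}e^{-c|x|^2}$, with a smaller $c$. Let $P(t)=\int h(t,x)\,dx$, and let $\mathcal R_\theta$ be the linear rotation of angle $\theta$. Since $B\circ\Phi_\tau=\mathcal R_{\Omega\tau}B$, Theorem~\ref{T2} also gives
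\begin{equation}\label{P}
P(t)=-t^{-2}\,\mathcal R_{\Omega\log t}\int a_\infty B^\perp+O(t^{-9/4}).
\end{equation}

{\bf Step 1: a corrector.} We isolate the direct response of the fluid to the force $aA$ by setting
\[
\omega^\flat(t)=\int_{t/e}^te^{(t-s)\Delta}\dv h(s)\,ds .
\]
Let $w^\flat$ be $t\,\omega^\flat$ in self-similar variables. With $\theta=t-s$, a convolution of Gaussians bounds the integrand by
\[
Ct^{-2}\theta^{-1/2}(1+\theta)^{-1}e^{-|x|^2/(5\theta+1/c)}\leq Ct^{-2}\theta^{-1/2}(1+\theta)^{-1}e^{-c'|x|^2/(1+\theta)}\,e^{-|x|^2/7t}.
\]
Integrating in $\theta$, we find
\begin{equation}\label{flat}
|w^\flat(\tau,\xi)|\leq Ct^{-3/2}\,\big(t^{-1/2}+|\xi|\big)^{-1}e^{-|\xi|^2/7}.
\end{equation}
Moreover $\partial_\tau w^\flat=\cL w^\flat+\dv(F_*^\perp-H_0)$. Here $H_0$ is the rescaled form of the boundary term $e^{-1}e^{(t-t/e)\Delta}h(t/e)$, so that $|H_0|\leq Ct^{-3/2}e^{-|\xi|^2/7}$.

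We next compute the size of $w^\flat$. With $\hat h(k)=\int e^{-ik\cdot x}h\,dx$,
\[
\hat\omega^\flat(t,k)=\int_{t/e}^te^{-(t-s)|k|^2}\,ik\cdot\hat h(s,k)\,ds .
\]
For $|k|\leq t^{-1/2}$ we have $|\hat\omega^\flat|\leq C|k|/t$. For $|k|\geq1$ we have $|k|e^{-\theta|k|^2}\leq C\theta^{-1/2}e^{-\theta/2}$, while $|h(s)|_2\leq Ct^{-2}$. So both regions contribute $O(t^{-2})$ in $L^2$. In the remaining region, \eqref{P} gives $\hat h(s,k)=P(t)+O(t^{-2}|k|+(t-s)t^{-3}+t^{-9/4})$. Hence
\[
\hat\omega^\flat(t,k)=i\,\frac{k\cdot P(t)}{|k|^2}+t^{-2}\,O\big(1+t^{-1}|k|^{-3}+t^{-1/4}|k|^{-1}\big),\qquad t^{-1/2}\leq|k|\leq1 .
\]
The error is again $O(t^{-2})$ in $L^2$. Therefore $\omega^\flat$ is, up to $O(t^{-2})$ in $L^2$, an odd function of norm $|P(t)|\sqrt{\tau/8\pi}$.

Now $|w^\flat|_2=t^{1/2}|\omega^\flat|_2$ and $|G^{-1/2}-\sqrt{4\pi}|\leq C|\xi|G^{-1/2}$. By \eqref{flat}, $\wn{|\xi|w^\flat}2=O(t^{-3/2})$. With \eqref{P} we conclude that
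\begin{equation}\label{size}
\wn{w^\flat}2=\kappa\sqrt\tau\,e^{-3\tau/2}+O(e^{-3\tau/2}),\qquad\wn{w^\flat-(w^\flat)^{\rm odd}}2=O(e^{-3\tau/2}).
\end{equation}

{\bf Step 2: the remainder.} The function $g=w-w_*-w^\flat$ solves \eqref{lin} with $H=H_1+H_2$, where
\begin{align*}
H_1&=(F-F_*)^\perp-\tv\,(w-w_*)-(v-v_*)(w_*-\alpha G),\\
H_2&=H_0-\alpha\,v^Gw^\flat-\alpha\,(\BS w^\flat)\,G .
\end{align*}
Since $|v^G|\leq C|\xi|$, \eqref{flat} and \eqref{BS1} give $\wn{H_2}2=O(e^{-3\tau/2})$. We have $\wn{w_*-\alpha G}4=O(e^{-\tau/2})$. So, by Propositions~\ref{Pconv} and~\ref{Pacc}, for $1\leq\gamma\leq\frac32$,
\begin{equation}\label{boot}
\wn{w-w_*}2\in\cO_\infty(\gamma)\quad\Longrightarrow\quad\wn{H_1}2\in\cO_2(\gamma+\tfrac12).
\end{equation}
The parameters $x_*$ and $t_*$ were chosen so that $\int x\,\omega_*=m$ and $\int|x|^2\omega_*=\mu+4\alpha t$. By Lemma~\ref{Lcons}, \eqref{rigid} and \eqref{flat}, the moments of $g$ are $O(e^{-3\tau/2})$, and so is $\wn{g-\Pi g}2$.

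By \eqref{first} and a Taylor expansion of $w_*$, the hypothesis of \eqref{boot} holds with $\gamma=1$. Lemma~\ref{Llin} and \eqref{size} then give $\wn{w-w_*}2\in\cO_\infty(\gamma_*)$, with $\gamma_*=\min(\sigma(\alpha),\frac32)$. This is part 1.

By Lemma~\ref{Lspec}, $\gamma_*>1$. A second use of \eqref{boot} yields $\int_\tau^{\tau+1}\wn H2^2=O(e^{-3\tau})$. By Lemmas~\ref{Lspec} and~\ref{Llin}, $\wn{g^{\rm odd}}2=O(e^{-3\tau/2})$, and the same holds for $g$ if $\sigma(\alpha)>\frac32$. Together with \eqref{size}, this proves part 2.

{\bf Step 3: the inner profile.} Let $\mathbf P$ be the Leray projector. In the original variables, \eqref{eqphi} gives
\[
\nabla^\perp(\omega-\omega_*)=\mathbf P(aA)+\mathbf P\big(\rho\,(\dot u-A)\big).
\]
By Proposition~\ref{Pacc} with $\gamma=\gamma_*>1$, the last term is $o(t^{-2})$ in $L^2$. The projector commutes with rigid motions. By Theorem~\ref{T2} and the Gaussian bound on $a$, $(a\circ\Phi_{\log t})B\to a_\infty B$ in $L^2$. With \eqref{AB} this gives the convergence in part 3, the limit being $\nabla^\perp W=-\mathbf P(a_\infty B)$.

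Suppose that $\nabla W=0$. Then $\dv(a_\infty B^\perp)=0$, that is, $B^\perp\cdot\nabla a_\infty=2\Omega\,a_\infty$. If $\Psi_s$ is the flow of the affine field $B^\perp$, this means that $a_\infty\circ\Psi_s=e^{2\Omega s}a_\infty$. Taking $L^\infty$-norms gives $a_\infty=0$, hence $\rho_0\equiv1$. The converse is clear.
\end{proof}

We end with data for which $\kappa\neq0$. Fix $\alpha\neq0$ and take $\omega_0=\alpha G$, $a_0=\nu\,\mathbf 1_Z$, where $Z$ is a disk. As $\nu\to0$, we have $m\to0$. By \eqref{rate} and \eqref{BS2}, $X$ converges on bounded time intervals to the flow of the Oseen vortex. The estimate of Theorem~\ref{T2} is uniform, so $Y_\infty$ converges locally uniformly to the map $Y_\infty^0$ associated with that vortex, which preserves $|y|$. Hence
\[
\nu^{-1}\int a_\infty\,(x-x_*)\,dx\longrightarrow\int_ZY_\infty^0(y)\,dy .
\]
This limit is not zero if $Z$ is a small disk around a fixed point other than the origin. For such a disk and small $\nu\neq0$, we have $\kappa\neq0$.

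\end{document}
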